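\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lap}{\lessapprox}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[]{Primes in arithmetic progressions with well-factorable weights: beyond the exponent $4/7$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N05, 11N13, 11N36, 11F72}
\keywords{Primes in arithmetic progressions, well-factorable weights, dispersion method, automorphic kernels}

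\begin{document}

\begin{abstract}
We prove that the primes up to $x$ are equidistributed in a fixed residue class on average against any well-factorable weight of level $x^{25/43-\varepsilon}$. This improves the level $x^{4/7-\varepsilon}$ obtained by Bombieri, Friedlander and Iwaniec in 1986, and it applies in particular to the lower-bound weights of the linear sieve. There are two new ingredients. The first is algebraic: any two factorizations of a well-factorable weight have a common refinement, whose coefficients can be bounded by means of the Mahler measure. The second is a Type-II estimate for the three-factor moduli produced by this refinement. It covers the convolutions with factors of sizes about $x^{3/7}$ and $x^{4/7}$, and it does not depend on progress towards Selberg's eigenvalue conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Fix a non-zero integer $a$, and let $\pi(x;q,a)$ count the primes $p\le x$ in the class $a \pmod q$. In order to sieve the shifted primes $p-a$ one needs the estimate
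\begin{equation}\label{eq:goal}
\sum_{\substack{q\le D\\(q,a)=1}}\lambda(q)\left(\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\right)\ll_A\frac{x}{(\log x)^A}
\end{equation}
with $D$ as large as possible. For arbitrary bounded $\lambda$, the Bombieri--Vinogradov theorem allows $D=x^{1/2-\varepsilon}$, and the Elliott--Halberstam conjecture would allow $D=x^{1-\varepsilon}$.

More is known when $\lambda$ factorizes. Fix $B\ge0$, and call a sequence $f$ \emph{divisor-bounded} if $|f(n)|\le\tau(n)^B$. A sequence $\lambda$ is \emph{well-factorable of level $D$} if, whenever $D=D_1D_2$ with $D_1,D_2\ge1$, it is the Dirichlet convolution of two divisor-bounded sequences supported on $[1,D_1]$ and $[1,D_2]$. Such a sequence is divisor-bounded, and is also well-factorable of every larger level. The notion is important because Iwaniec \cite{Iw} expressed the remainder of the linear sieve, for both upper and lower bounds, through weights of this kind.

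For well-factorable weights, \eqref{eq:goal} was proved with the exponent $9/17$ by Fouvry and Iwaniec \cite{FI}, with $17/32$ by Fouvry \cite{Fo}, and in 1986 with $4/7$ by Bombieri, Friedlander and Iwaniec \cite[Theorem 10]{BFI}. As far as we know, $4/7$ has since been exceeded only for narrower classes of weights. For triply well-factorable weights, Maynard \cite{M2}, Lichtman \cite{Lic} and Pascadi \cite{Pa} reached $3/5$, $66/107$ and $5/8$. The upper-bound weights of the linear sieve have some additional flexibility, and for these Maynard reached $7/12$ and Pascadi $3/5$. Yang \cite{Ya} obtained larger well-factorable levels for certain convolutions in place of the primes.

Recently Li \cite{Li} found a Type-II estimate for convolutions with both factors close to $x^{1/2}$. He deduced the exponent $8/15$ for bilinear weights, and exponents tending to $4/7$ for multilinear weights with many factors.

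\subsection{Main Results}
We pass the exponent $4/7$ for all well-factorable weights.

\begin{theorem}\label{thm:main}
Let $a\ne0$ be a fixed integer and let $\varepsilon,A>0$. If $\lambda$ is well-factorable of level $D\le x^{25/43-\varepsilon}$, then
$$
\sum_{\substack{q\le D\\(q,a)=1}}\lambda(q)\left(\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\right)\ll_{a,\varepsilon,A,B}\frac{x}{(\log x)^A}.
$$
\end{theorem}

The theorem can be substituted for \cite[Theorem 10]{BFI} wherever that result is used. For example, the level $4/7$ gives the following statement with $2/7$ in place of $25/86$.

\begin{corollary}\label{cor:sift}
Let $h\neq0$ be even and let $\varepsilon>0$ be small. For large $x$, there are $\gg_{h,\varepsilon} x/(\log x)^2$ primes $p\le x$ such that $p+h$ has no prime factor below $x^{25/86-\varepsilon}$.
\end{corollary}
\begin{proof}
Apply the lower-bound sieve of \cite{Iw} with level $D=x^{25/43-\varepsilon}$ and sifting limit $z=x^{25/86-\varepsilon}$. The main term has the stated order because $\log D/\log z>2$. Theorem~\ref{thm:main} bounds the remainder.
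\end{proof}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\hline
&Weights&Exponent\\
\hline
Fouvry--Iwaniec \cite{FI}&well-factorable&$9/17\approx0.5294$\\
Fouvry \cite{Fo}&well-factorable&$17/32\approx0.5313$\\
B--F--I \cite{BFI}&well-factorable&$4/7\approx0.5714$\\
Theorem~\ref{thm:main}&well-factorable&$25/43\approx0.5814$\\
\hline
Li \cite{Li}&bilinear, suitable sizes&$8/15\approx0.5333$\\
Li \cite{Li}&multilinear, many factors&tends to $4/7$\\
Pascadi \cite{Pa}&upper-bound linear sieve&$3/5$\\
Pascadi \cite{Pa}&triply well-factorable&$5/8$\\
\hline
\end{tabular}
\medskip
\caption{Exponents for which \eqref{eq:goal} holds}
\end{table}

\subsection{A new Type-II estimate near $x^{3/7}$}
Put $z_0:=x^{1/(\log\log x)^3}$, and call a positive integer \emph{rough} if it has no prime factor below $z_0$. For a finitely supported $f$ and $(q,a)=1$, let
$$
\Delta(f;q):=\sum_{n\equiv a\ (\mathrm{mod}\ q)}f(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}f(n).
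$$
We call $(\alpha,\beta)$ a \emph{standard pair} of sizes $(N,M)$ if $\alpha_n$ and $\beta_m$ are divisor-bounded and supported on $n\sim N$ and $m\sim M$, and if $\alpha$ is supported on rough numbers and satisfies the Siegel--Walfisz condition
\begin{equation}\label{eq:SW}
\sum_{\substack{n\equiv b\ (\mathrm{mod}\ l)\\(n,g)=1}}\alpha_n-\frac1{\varphi(l)}\sum_{(n,gl)=1}\alpha_n\ll_A\frac{N\tau(g)^{O(1)}}{(\log N)^A}
\end{equation}
for all $g,l\ge1$, $(b,l)=1$ and $A>0$. We want to prove
\begin{equation}\label{eq:II}
\sum_{(q,a)=1}\lambda(q)\Delta(\alpha*\beta;q)\ll_A\frac{x}{(\log x)^A},\qquad x=MN.
\end{equation}

Write $N=x^\nu$ with $2/5\le\nu\le1/2$, and let $\lambda$ be well-factorable. Then \cite[Theorem 1]{BFI} gives the exponent $1-\nu$. Li's estimate \cite[Theorem 1.4]{Li} gives at most $(1+3\nu)/4$, even under Selberg's eigenvalue conjecture. Both are equal to $4/7$ at $\nu=3/7$. The next theorem does better at this point.

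\begin{theorem}[Type-II estimate]\label{thm:II}
Let $x=MN$ with $x^{5/12}\le N\le M$, and let $(\alpha,\beta)$ be a standard pair of sizes $(N,M)$. Let $R,S,U\ge1$ satisfy
\begin{equation}\label{eq:cond}
R\le Nx^{-\varepsilon},\qquad RS\le Mx^{-\varepsilon},\qquad R^2S^7U^8\le x^{2-\varepsilon},\qquad SU\le x^{1/6}.
\end{equation}
Let $\lambda=\lambda_1*\lambda_2*\lambda_3$, where $\lambda_1,\lambda_2,\lambda_3$ are complex sequences supported on $[1,R]$, $[1,S]$, $[1,U]$. If $\lambda$ is divisor-bounded, then \eqref{eq:II} holds.
\end{theorem}

No bound is assumed on the individual $\lambda_i$. This matters, because the factors to which we apply the theorem come from an algebraic construction.

\begin{corollary}\label{cor:II}
Let $x=MN$ and $N=x^\nu$ with $5/12\le\nu\le1/2$. Then \eqref{eq:II} holds for every standard pair of sizes $(N,M)$ and every well-factorable $\lambda$ of level $x^{\theta(\nu)-\varepsilon}$, where
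$$
\theta(\nu):=\max\left(\frac{8-\nu}{13},\ \frac{1+3\nu}{4}\right).
$$
\end{corollary}

The minimum of $\theta(\nu)$ is $\theta(19/43)=25/43$. For balanced convolutions we get $\theta(1/2)=5/8$, whereas \cite[Theorem 1.4]{Li} gives $66/107$ unconditionally.

\subsection{Outline of the method}
The definition of a well-factorable weight supplies a separate factorization for each choice of $D_1$, and states no relation between them. However, finitely supported sequences form a unique factorization domain under convolution. We take the factorizations with $D_1\approx N$ and $D_1\approx M$, and pass to their common refinement. This gives $\lambda=\lambda_1*\lambda_2*\lambda_3$ with $R<N$ and $RS<M$. The new factors need not be bounded. An inequality of Mahler shows that they are small enough at integers with few prime factors, and the other moduli can be discarded.

For Theorem~\ref{thm:II}, write the modulus as $rsu$. We compare the congruence $mn\equiv a\pmod{rsu}$ with the same congruence modulo $r$, which the large sieve can handle. The difference is described by a divisor sum of mean zero, evaluated at $(mn-a)/r$. A first application of Cauchy's inequality replaces $n$ by a pair $n_0,n_1=n_0-kr$. A second one, with $n_0,n_1,r$ and one copy of $s$ outside, replaces $m$ by a pair $m_0,m_1=m_0+trs$. The shifts have sizes $K=N/R$ and $T=M/(RS)$, so the first two conditions in \eqref{eq:cond} control the diagonal terms.

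It remains to count integer matrices of determinant $a$ subject to a divisibility condition on each of the four numbers $(n_im_j-a)/r$. There are about $S^3U^4$ choices for the divisors, and the trivial bound for the whole sum is $xKT$. The shift $k$ acts on the matrices from the left and the shift $t$ from the right. A theorem of Grimmelt and Merikoski \cite{GM} exploits both averages, and gives in effect an error of size $(xKT)^{1/2}$ for each choice. This is enough when $(S^3U^4)^2<xKT$, which is the third condition in \eqref{eq:cond}.

When $S=1$, our second application of Cauchy's inequality is the one introduced by Li \cite{Li}, carried out before Poisson summation rather than after it. For $S>1$ it is essential to retain the whole congruence $n_0\equiv n_1\pmod k$. This is close in spirit to Maynard's de-amplification \cite{M1}. The separation of characters of small conductor follows Drappeau \cite{Dr}, and the use of the divisor bound to sum automorphic kernels over the level follows \cite{GM2}.

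\subsection{Scope and limitations}
Theorem~\ref{thm:main} does not improve Pascadi's exponents for his two special classes of weights, and it says nothing about sums with absolute values. The residue $a$ is fixed, and the constants are ineffective. Apart from classical tools, we quote only \cite[Theorem 1]{BFI} and Theorem 1.1 of the preprint \cite{GM}. Both are stated in Section~\ref{sec:prelim}.

Section~\ref{sec:alg} contains the algebraic argument. The main analytic estimate is proved in Sections~\ref{sec:disp} and~\ref{sec:count}. We deduce Theorem~\ref{thm:II} and Corollary~\ref{cor:II} in Section~\ref{sec:II}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}.

\subsection*{Notation}
The number $x$ is large, $\varepsilon$ and $\delta$ are small, and $p$ denotes a prime. Implied constants may depend on $a,\varepsilon,\delta,A,B$ and the constants in \eqref{eq:SW}. The notation $n\sim N$ means $N<n\le2N$, and $\Omega(n)$ is the number of prime factors of $n$ with multiplicity. We set
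$$
Y:=(\log\log x)^2,\qquad y_0:=z_0^Y=x^{1/\log\log x}.
$$
An integer is \emph{$z_0$-smooth} if all its prime factors are below $z_0$. Rough numbers are coprime to $a$, since $x$ is large.

We write $f\lap g$ for $|f|\le g\exp(O((\log\log x)^3))$. A non-zero integer of size $x^{O(1)}$ has $O((\log\log x)^3)$ prime factors $p\ge z_0$, and so it has $\lap1$ rough divisors. For fixed $c>0$, a bound $\lap xz_0^{-c}$ implies the bound $\ll_A x/(\log x)^A$. Finally, $\psi$ is a fixed smooth function with $\mathbf 1_{[1,2]}\le\psi\le\mathbf 1_{[1/2,5/2]}$.

\section{Preliminary Lemmas}\label{sec:prelim}

\subsection{Sparse sets}
By Rankin's trick, for all fixed $A$ and $C$,
\begin{equation}\label{eq:rankin}
\sum_{\substack{n\le5x\\\Omega(n)>Y}}\frac{\tau(n)^C}{\varphi(n)}\le\left(\frac23\right)^{Y}\sum_{n\le5x}\frac{\tau(n)^C(3/2)^{\Omega(n)}}{\varphi(n)}\ll(\log x)^{-A}.
\end{equation}
In particular, only $O(x/(\log x)^A)$ integers $n\le5x$ have $\Omega(n)>Y$.

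\begin{lemma}\label{lem:trivial}
Let $f$ be supported on at most $\rho x$ integers of $[1,4x]$, with $f(n)\ll\tau(n)^{O(1)}\log x$. Then
$$
\sum_{\substack{q\le x^{3/4}\\(q,a)=1}}\tau(q)^B|\Delta(f;q)|\ll(\rho^{1/2}x+x^{3/4})(\log x)^{O(1)}.
$$
Moreover, for any $\rho$, the moduli with $\Omega(q)>Y$ contribute $O_A(x/(\log x)^A)$ to this sum.
\end{lemma}
\begin{proof}
An integer $n\ne a$ occurs in the first sum defining $\Delta$ with total weight at most $\tau(|n-a|)^{B+1}$, and in the second with total weight $(\log x)^{O(1)}$. The first claim follows from Cauchy's inequality and the moments of $\tau$; the term $x^{3/4}$ accounts for $n=a$. If $\Omega(q)>Y$, then the first sum involves only $n=a$ and integers with $\Omega(|n-a|)>Y$. The second claim therefore follows in the same way, using \eqref{eq:rankin} for both sums.
\end{proof}

\subsection{Characters of small conductor}
Put $F:=z_0^{1/10}$. For $(q,a)=1$ define
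$$
\Delta^\flat(f;q):=\sum_{n\equiv a\ (\mathrm{mod}\ q)}f(n)-\frac1{\varphi(q)}\sum_{\substack{\chi\ (\mathrm{mod}\ q)\\\operatorname{cond}\chi\le F}}\overline\chi(a)\sum_nf(n)\chi(n).
$$

\begin{lemma}\label{lem:LS}
Let $f=\alpha*\beta$ for a standard pair with $MN=x$ and $x^{1/4}\le N\le M$. Then, with both sums restricted to $(q,a)=1$,
\begin{align}
\sum_{q\le x}\tau(q)^B|\Delta(f;q)-\Delta^\flat(f;q)|&\ll_A\frac{x}{(\log x)^A},\label{eq:LS1}\\
\sum_{q\le x^{1/2-\delta}}|\Delta^\flat(f;q)|&\lap\frac xF.\label{eq:LS2}
\end{align}
\end{lemma}
\begin{proof}
If $\chi$ modulo $q=gl$ is induced by a primitive $\chi^*$ modulo $l$, then $\sum_nf(n)\chi(n)=\alpha_g(\chi^*)\beta_g(\chi^*)$, where $\alpha_g(\chi^*)=\sum_{(n,g)=1}\alpha_n\chi^*(n)$ and similarly for $\beta$. The large sieve \cite[Chapter 7]{IK} gives, uniformly in $g$,
$$
\sum_{l\sim H}\frac1{\varphi(l)}\sum_{\chi^*\ (\mathrm{mod}\ l)}|\alpha_g(\chi^*)\beta_g(\chi^*)|\ll x(\log x)^{O(1)}\left(\frac1H+\frac1{N^{1/2}}+\frac H{x^{1/2}}\right).
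$$
Summing over $g$ with weight $1/\varphi(g)$, and over dyadic $H$ with $F\le H\le x^{1/2-\delta}$, proves \eqref{eq:LS2}. Only the conductors $1<l\le F$ occur in \eqref{eq:LS1}. For $l>(\log x)^C$ with $C$ large we use the same bound together with $\tau(l)^B\ll l^{1/2}$. For smaller $l$ we apply \eqref{eq:SW} to $\alpha_g(\chi^*)$.
\end{proof}

\subsection{The Type-II estimate of Bombieri, Friedlander and Iwaniec}
\begin{lemma}\label{lem:BFI}
Let $(\alpha,\beta)$ be a standard pair of sizes $(N,M)$, and let $x=MN$. Let $\lambda=\lambda_1*\lambda_2$ with $\lambda_i$ divisor-bounded and supported on $[1,D_i]$. Then \eqref{eq:II} holds if
$$
D_1\le Nx^{-\varepsilon},\qquad N^2D_2\le x^{1-\varepsilon},\qquad ND_1D_2^5\le x^{2-\varepsilon},\qquad N^2D_1D_2^4\le x^{2-\varepsilon}.
$$
\end{lemma}
This is \cite[Theorem 1]{BFI}, summed over dyadic ranges of the two moduli.

\subsection{Automorphic kernels}
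Let $\mathrm G=\SL_2(\mathbb R)$. For $\rho>0$ and a real $2\times2$ matrix $h=(h_{ij})$, put
$$
\|h\|_\rho:=\left(h_{11}^2+(h_{12}/\rho)^2+(\rho h_{21})^2+h_{22}^2\right)^{1/2}.
$$
This is the Frobenius norm of a diagonal conjugate of $h$, so it is submultiplicative.

\begin{theorem}[Grimmelt--Merikoski]\label{thm:GM}
Let $\Gamma=\Gamma_0(\fq)$ and $L_1,L_2,L_3\ge1$. Let $\Phi(g)=\phi(g_{11},g_{21},g_{22})$ for $g\in \mathrm G$, where $\phi(y_1,y_2,y_3)$ is smooth, supported on $|y_i|\in[L_i,2L_i]$, and satisfies
$$
\partial_1^{j_1}\partial_2^{j_2}\partial_3^{j_3}\phi\ll L_1^{-j_1}L_2^{-j_2}L_3^{-j_3}\qquad(j_1+j_2+j_3\le10).
$$
Let $(\sigma_k)$ and $(\tau_t)$ be finite families in $\mathrm G$, and let $|\omega_t|\le1$. If $X_0,X_1,X_2\ge1$ and $X_0X_1X_2\ge L_1L_3$, then
$$
\sum_{k,t}\omega_t\Bigg(\sum_{\gamma\in\Gamma}\Phi(\sigma_k^{-1}\gamma\tau_t)-\frac{\int_{\mathrm G}\Phi}{\operatorname{vol}(\Gamma\backslash \mathrm G)}\Bigg)\ll\fq^{o(1)}(L_1L_3)^{1/2+o(1)}X_0^{1/4}(\cK_1\cK_2)^{1/2},
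$$
where, with $\rho_1=L_1/L_2$ and $\rho_2=L_3/L_2$,
$$
\cK_1=\sum_{k,k'}\sum_{\substack{h\in\sigma_k^{-1}\Gamma\sigma_{k'}\\\|h\|_{\rho_1}\le3X_1}}\frac1{\|h\|_{\rho_1}},\qquad
\cK_2=\sum_{t,t'}\sum_{\substack{h\in\tau_t^{-1}\Gamma\tau_{t'}\\\|h\|_{\rho_2}\le3X_2}}\frac1{\|h\|_{\rho_2}}.
$$
\end{theorem}
This is \cite[Theorem 1.1]{GM} for the trivial character. In the two kernels on the right-hand side of that theorem we have dropped the subtracted integrals, which are non-negative, and inserted the pointwise majorant given there. The exponent $1/4$ comes from Selberg's lower bound $3/16$ for the first eigenvalue \cite{Se}. Any exponent below $1/2$ would serve equally well.

\section{Refining factorizations}\label{sec:alg}
Let $\mathcal A$ be the ring of finitely supported sequences $\mathbb N\to\mathbb C$ under Dirichlet convolution. The map
$$
f\longmapsto\sum_nf(n)\prod_pX_p^{v_p(n)}
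$$
identifies $\mathcal A$ with the polynomial ring $\mathbb C[X_2,X_3,X_5,\dots]$. Hence $\mathcal A$ is a unique factorization domain.

For $f\ne0$, let $\ell(f)$ be the largest $n$ with $f(n)\ne0$. Then $\ell(f*g)=\ell(f)\ell(g)$, since exactly one non-zero term contributes to $f*g$ at this integer and none contributes beyond it. In particular, $\ell(f)\le\ell(g)$ whenever $f$ divides $g\neq0$.

\begin{lemma}\label{lem:refine}
Let $\lambda\ne0$ be well-factorable of level $D$, and let $1\le D_1\le D_2\le D$. Then $\lambda=\lambda_1*\lambda_2*\lambda_3$ with $\lambda_i\in\mathcal A$, where $R=\ell(\lambda_1)$, $S=\ell(\lambda_2)$ and $U=\ell(\lambda_3)$ satisfy
$$
R\le D_1,\qquad RS\le D_2,\qquad S\le D/D_1,\qquad U\le D/D_2,\qquad RSU\le D.
$$
\end{lemma}
\begin{proof}
Write $\lambda=f_1*g_1=f_2*g_2$ with $\ell(f_i)\le D_i$ and $\ell(g_i)\le D/D_i$. Let $\lambda_1$ be a greatest common divisor of $f_1$ and $f_2$. Write $f_1=\lambda_1*f_1'$ and $f_2=\lambda_1*\lambda_2$, and put $\lambda_3=g_2$. Then $f_1'*g_1=\lambda_2*g_2$, and $\lambda_2$ is coprime to $f_1'$, so $\lambda_2$ divides $g_1$. All five inequalities now follow from the multiplicativity of $\ell$.
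\end{proof}

Factors of a bounded sequence can be very large, as one sees by factoring $X_2^j-1$ over $\mathbb C$. This does not happen at integers with few prime factors.

\begin{lemma}\label{lem:mahler}
Let $\lambda=\lambda_1*\lambda_2*\lambda_3\ne0$ with $\lambda_i\in\mathcal A$. Suppose that $\lambda$ is divisor-bounded and $\ell(\lambda)\le x$. Then
$$
\lambda_1(n_1)\lambda_2(n_2)\lambda_3(n_3)\lap1\qquad\text{whenever }\Omega(n_1n_2n_3)\le Y.
$$
\end{lemma}
\begin{proof}
Set $X_p=0$ for every $p\nmid n_1n_2n_3$. This turns $\lambda$ and $\lambda_i$ into polynomials $P$ and $P_i$ in at most $Y$ variables, with $P=P_1P_2P_3$. Since $\ell(\lambda_i)\le x$, each of them has degree at most $L:=\log x/\log2$ in each variable. We may assume that no $P_i$ vanishes.

Let $\mathsf M(P)$ be the Mahler measure, that is, the exponential of the mean of $\log|P|$ over the unit torus. It is multiplicative, and is at most the sum of the moduli of the coefficients. By \cite{Ma}, if a polynomial has degree $d_p$ in $X_p$, then its coefficient of $\prod X_p^{j_p}$ has modulus at most $\prod\binom{d_p}{j_p}$ times its Mahler measure. Hence $|\lambda_i(n_i)|\le L^{\Omega(n_i)}\mathsf M(P_i)$.

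The polynomial $P$ has at most $(L+1)^Y$ non-zero coefficients, each of modulus at most $(L+1)^{BY}$. Therefore
$$
\prod_i|\lambda_i(n_i)|\le L^Y\mathsf M(P)\le(L+1)^{(B+2)Y}\lap1.\qedhere
$$
\end{proof}

\section{The dispersion method}\label{sec:disp}
In this section and the next, $0<\delta\le1/6$, $x=MN$, $S,U\ge1$, $Q:=SU$, and
\begin{equation}\label{eq:hyp}
x^{5/12}\le N\le M,\quad x^{1/5}\le R\le Nx^{-\delta},\quad RS\le Mx^{-\delta},\quad R^2Q^7U\le x^{2-\delta},\quad Q\le x^{1/6}.
\end{equation}
We also fix a $z_0$-smooth integer $d\le y_0$.

\begin{proposition}\label{prop:disp}
Let $\alpha_n\lap1$. Let $c(s,u)\lap1$ be supported on rough $s\le S$ and rough $u\le U$, and suppose that $\sum_{s,u}c(s,u)/(su)=0$. Put $G(w):=\sum_{su\mid w}c(s,u)$. Then
$$
\sum_{\substack{r\sim R,\ d\mid r\\(r,a)=1}}\ \sum_{m\sim M}\Bigg|\sum_{\substack{n\sim N\\mn\equiv a\ (\mathrm{mod}\ r)}}\alpha_nG\left(\frac{mn-a}r\right)\Bigg|^2\lap\frac{MN^2}{dRz_0^{1/2}}.
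$$
\end{proposition}

We prove this here, apart from a matrix count which is postponed to Section~\ref{sec:count}. Put $\eta(q):=\sum_{su=q}c(s,u)$. Then $\eta$ is supported on rough $q\le Q$, and
\begin{equation}\label{eq:eta}
\eta(q)\lap1,\qquad G(w)=\sum_{q\mid w}\eta(q),\qquad\sum_q\frac{\eta(q)}q=0.
\end{equation}
In particular $G(w)\lap1$ for $0<|w|\ll x$.

\subsection{A second application of Cauchy's inequality}
Majorize the condition $m\sim M$ by $\psi(m/M)$ and expand the square, with variables $n$ and $n'$. Since $(r,a)=1$, we have $(mn,r)=1$ and $n'=n-kr$, where
$$
|k|\le K:=N/R.
$$
The terms with $k=0$ contribute $\lap(R/d)\cdot N\cdot M/R=MN/d$. This is acceptable because $K\ge x^\delta$.

Let $k\ne0$ and $w=(mn-a)/r$, so that $(mn'-a)/r=w-km$. We open the definition of $G(w-km)$ and split $s$ into $O(\log x)$ ranges $s\sim S_1$ with $1/2\le S_1\le S$. It then suffices to bound
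$$
\mathcal V:=\sum_{\substack{s\sim S_1\\ \text{rough}}}\ \sum_{0<|k|\le K}\ \sum_{\substack{n\sim N,\ r\sim R\\(n,r)=1,\ d\mid r}}|I(s,k,n,r)|,
$$
where
$$
I(s,k,n,r):=\sum_{m:\ r\mid mn-a}\psi\left(\frac mM\right)G(w)\sum_{u:\ su\mid w-km}\overline{c(s,u)}.
$$
The sum $\mathcal V$ has $O(S_1N^2/d)$ terms. Hence $\mathcal V^2\ll S_1N^2\mathcal Z/d$, where
$$
\mathcal Z:=\sum_{\substack{s\sim S_1\\ \text{rough}}}\ \sum_{0<|k|\le K}\ \sum_{\substack{(n,r)=1\\d\mid r}}\psi\left(\frac nN\right)\psi\left(\frac rR\right)|I(s,k,n,r)|^2.
$$
Put
$$
T:=\frac M{RS_1}\ge x^\delta,\qquad Z_0:=\frac{xKT}d=\frac{S_1N^2T^2}d.
$$
Since $S_1N^2Z_0/d=(MN^2/(dR))^2$, the proposition will follow from
\begin{equation}\label{eq:target}
\mathcal Z\lap Z_0/z_0.
\end{equation}

Expand $|I|^2$, with variables $m_0$ and $m_1$, and write
$$
n_0=n,\qquad n_1=n-kr,\qquad w_{ij}=\frac{n_im_j-a}r\quad(i,j\in\{0,1\}).
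$$
The integers $w_{ij}$ are $O(x)$, and they are non-zero because $m_j>|a|>0$. In every term we have $s\mid w_{1j}$, that is, $n_1m_j\equiv a\pmod{rs}$. Here $(n_1,r)=1$, and also $(n_1,s)=1$ because $(s,a)=1$. Thus $m_0$ and $m_1$ lie in a single class modulo $rs$ determined by $(s,k,n,r)$, and
$$
m_1=m_0+trs,\qquad|t|\le4T.
$$

Call the tuples $(s,k,n,r,t,m_0)$ arising in this way \emph{configurations}. There are $O(T)$ values of $m_0$ for each choice of the other entries, so there are $O(Z_0)$ configurations. Each contributes
\begin{equation}\label{eq:term}
W\sum_{\substack{q_0\mid w_{00},\ q_1\mid w_{01}\\su_0\mid w_{10},\ su_1\mid w_{11}}}\eta(q_0)\overline{\eta(q_1)}\,\overline{c(s,u_0)}c(s,u_1)
\end{equation}
to $\mathcal Z$, where
$$
W:=\psi(n/N)\psi(r/R)\psi(m_0/M)\psi(m_1/M).
$$
The sum \eqref{eq:term} is $\lap1$ even with absolute values inside. Hence the terms with $t=0$ contribute $\lap Z_0/T$, which is acceptable. From now on $t\ne0$.

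\subsection{Common factors}
We remove the terms in which some prime $p$ divides two of $s,q_0,q_1,u_0,u_1$. Necessarily $z_0\le p\le Q$. We claim that for a given $p$ the number of configurations containing such a term is
\begin{equation}\label{eq:deg}
\ll\frac{Z_0}p\left(\frac1p+\frac1T\right).
\end{equation}
Note that $p\mid w_{ij}$ means $n_im_j\equiv a\pmod{rp}$. It implies $p\nmid n_im_j$, and it determines $m_j$ modulo $rp$. Note also that
$$
w_{0j}-w_{1j}=km_j,\qquad w_{i1}-w_{i0}=tsn_i.
$$

\emph{Case 1: $p\mid s$.} There are $O(S_1/p)$ such $s$. If $p\mid u_j$, then $m_j$ is determined modulo $rsp$, which leaves $O(T/p+1)$ values of $m_0$ for each $t$. If $p\mid q_j$, then $p$ divides both $w_{0j}$ and $w_{1j}$. Hence $p\mid k$, which leaves $O(K/p)$ values of $k$. Either way \eqref{eq:deg} holds.

\emph{Case 2: $p\nmid s$.} Now $p$ divides two of the four numbers $w_{ij}$. One of these divisibilities determines some $m_j$ modulo $[rp,rs]=rsp$, which again leaves $O(T/p+1)$ values of $m_0$. It remains to save a factor $p$ in the choice of $(k,n,t)$.

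If the two numbers have the same index $j$, then $p\mid k$. If they have the same index $i$, then $p\mid t$. Otherwise $n_0m_j\equiv a\equiv n_1m_{1-j}\pmod{rp}$ for some $j$. This gives $n_0n_1(m_{1-j}-m_j)\equiv a(n_0-n_1)\pmod{rp}$, that is,
$$
\pm ts\,n(n-kr)\equiv ak\pmod p.
$$
Then either $p\mid t$, or $n$ lies in $O(1)$ classes modulo $p$. Since $kt\ne0$ and $p\le N$, each alternative saves a factor $p$. This proves \eqref{eq:deg}.

Summing over $p$, we find that the removed terms contribute $\lap Z_0(1/z_0+1/T)$, which is acceptable.

\subsection{The coprime terms}
Let $\mathcal Q$ be the set of quintuples $\bq=(s,q_0,q_1,u_0,u_1)$ of pairwise coprime rough integers with $s\sim S_1$, $q_0,q_1\le Q$ and $u_0,u_1\le U$. What is left of $\mathcal Z$ is
$$
\mathcal Z'=\sum_{\bq\in\mathcal Q}\eta(q_0)\overline{\eta(q_1)}\,\overline{c(s,u_0)}c(s,u_1)\,\mathcal C(\bq),\qquad
\mathcal C(\bq):=\sum_{\substack{0<|k|\le K\\0<|t|\le4T}}\ \sum_{n,r,m_0}W.
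$$
The innermost sum is subject to $(n,r)=1$, $r\mid nm_0-a$ and
\begin{equation}\label{eq:div}
d\mid r,\qquad q_0\mid w_{00},\qquad q_1\mid w_{01},\qquad su_0\mid w_{10},\qquad u_1\mid w_{11}.
\end{equation}
We have omitted the condition $s\mid w_{11}$, which follows from $s\mid w_{10}$. Write
$$
\fq:=dsq_0q_1u_0u_1,\qquad\iota(n):=[\SL_2(\Z):\Gamma_0(n)]=n\prod_{p\mid n}\left(1+\frac1p\right).
$$

\begin{proposition}\label{prop:count}
There are numbers $\mathcal M(s)\ll xKT$, independent of $q_0,q_1,u_0,u_1$, such that
$$
\sum_{\bq\in\mathcal Q}\left|\mathcal C(\bq)-\frac{\mathcal M(s)}{\iota(\fq)}\right|\ll x^{1-\delta/5}KT.
$$
\end{proposition}

Assume this for the moment. The error term is acceptable for \eqref{eq:target}, since $dz_0=x^{o(1)}$. In the main term we use the multiplicativity of $\iota$ and sum over $q_0$ first. As all the variables are rough, \eqref{eq:eta} gives
$$
\sum_{(q_0,\,sq_1u_0u_1)=1}\frac{\eta(q_0)}{\iota(q_0)}=\sum_{q_0}\eta(q_0)\left(\frac1{\iota(q_0)}-\frac1{q_0}\right)-\sum_{(q_0,\,sq_1u_0u_1)>1}\frac{\eta(q_0)}{\iota(q_0)}\lap\frac1{z_0}.
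$$
The remaining variables are summed trivially, using $\iota(n)\ge n$. We obtain $\mathcal Z'\lap xKT/(dz_0)=Z_0/z_0$. This proves \eqref{eq:target}, and with it Proposition~\ref{prop:disp}.

\section{The matrix count}\label{sec:count}
In this section we prove Proposition~\ref{prop:count}.

\subsection{Passage to a congruence subgroup}
The triples $(n,r,m_0)$ with $(n,r)=1$ and $r\mid nm_0-a$ correspond to integer matrices $\mat{n}{w_{00}}{r}{m_0}$ of determinant $a$ with primitive first column. Such a matrix is uniquely of the form
$$
gJ,\qquad g\in\SL_2(\Z),\quad J=\mat1b0a,\quad0\le b<|a|.
$$
We treat each $b$ separately. We have $n=g_{11}$, $r=g_{21}$, $m_0=br+ag_{22}$ and
$$
r=(0,1)\,g\binom10,\qquad w_{ij}=(1,-ik)\,g\binom{b+jts}{a}.
$$
The five moduli in \eqref{eq:div} are pairwise coprime. Use the Chinese remainder theorem to define a row $\mathbf y_k$ and a column $\mathbf v_t$ modulo $\fq$ as follows.
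$$
\begin{array}{c|ccccc}
\text{modulus}&d&q_0&q_1&su_0&u_1\\\hline
\mathbf y_k&(0,1)&(1,0)&(1,0)&(1,-k)&(1,-k)\\
\mathbf v_t^{\mathsf T}&(1,0)&(b,a)&(b+ts,a)&(b,a)&(b+ts,a)
\end{array}
$$
Then \eqref{eq:div} says exactly that $\mathbf y_kg\mathbf v_t\equiv0\pmod\fq$. Both vectors are primitive modulo $\fq$, because the last four moduli are coprime to $a$. We may therefore choose $\sigma_k,\tau_t\in\SL_2(\Z)$ such that, modulo $\fq$, the bottom row of $\sigma_k$ is $\mathbf y_k$ and the first column of $\tau_t^{-1}$ is $\mathbf v_t$. Now \eqref{eq:div} is equivalent to
$$
g\in\sigma_k^{-1}\Gamma_0(\fq)\tau_t.
$$

Next we separate $t$ from the weight $W$. Put $y=tsR/M$, so that $|y|\le8$ and $m_1/M=m_0/M+yr/R$. Multiply $W$ by a fixed smooth compactly supported function of $y$ which equals $1$ on $[-8,8]$, and apply Fourier inversion in $y$. This gives
$$
W=\int_{\mathbb R}\Phi_\xi(g)\,e^{2\pi i\xi tsR/M}\frac{d\xi}{1+\xi^2}.
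$$
Since $R=o(M)$, the function $\Phi_\xi$ is supported on $g_{11}\asymp N$, $g_{21}\asymp R$, $|g_{22}|\asymp M$. Two integrations by parts in $y$ show that it satisfies the derivative bounds of Theorem~\ref{thm:GM} uniformly in $\xi$. After a smooth partition into $O(1)$ pieces, that theorem applies with $L_1L_3\asymp x$, $\rho_1\asymp K$ and $\rho_2\asymp M/R$.

The Haar measure is a constant multiple of $dg_{11}\,dg_{21}\,dg_{22}/|g_{21}|$, so $\int_{\mathrm G}\Phi_\xi\ll x$. Also $\operatorname{vol}(\Gamma_0(\fq)\backslash \mathrm G)$ is a constant multiple of $\iota(\fq)$. Hence the main terms add up to $\mathcal M(s)/\iota(\fq)$, with $\mathcal M(s)$ as required.

We choose
$$
X_1:=\frac NR+Q^2+\frac{Q^3UR}N,\qquad X_2:=\frac MR+Q^2+\frac{Q^4R}M.
$$
Using $N\le M$, $U\le Q$ and \eqref{eq:hyp}, we find
\begin{equation}\label{eq:X1X2}
X_1X_2\ll\frac x{R^2}+\frac{MQ^2}R+\frac{Q^4M}N+\frac{Q^6R}N+\frac{Q^7UR^2}x\ll x^{1-\delta}.
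\end{equation}
Indeed, the first three terms are at most $x^{5/6}$, and the last two are at most $x^{1-\delta}$. We may thus take $X_0\asymp x/(X_1X_2)\gg x^\delta$. By Cauchy's inequality, the sum in Proposition~\ref{prop:count} is bounded by $O(1)$ expressions of the form
\begin{equation}\label{eq:afterGM}
x^{1/2+o(1)}X_0^{1/4}\Bigg(\sum_{\bq\in\mathcal Q}\cK_1(\bq)\Bigg)^{1/2}\Bigg(\sum_{\bq\in\mathcal Q}\cK_2(\bq)\Bigg)^{1/2}.
\end{equation}

\subsection{An elementary lemma}
For a matrix $h$ and integers $y,y'$ write
$$
h[y,y']:=(1,-y)\,h\binom{y'}1=h_{11}y'+h_{12}-h_{21}yy'-h_{22}y.
$$
In particular $h[0,0]=h_{12}$.

\begin{lemma}\label{lem:mat}
Let $e\in\{1,a^2\}$ and $1\le\rho,X\ll x$. Let $\mathcal H$ be the set of integer matrices $h$ with $\det h=e$ and $\|h\|_\rho\le X$.
\begin{enumerate}
\item We have $\sum_{h\in\mathcal H}\|h\|_\rho^{-1}\ll x^{o(1)}(X+\rho)$.
\item For given integers $y,y'\ll\rho$, the matrices with $h[y,y']=0$ contribute $O(\log x)$ to this sum.
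\item For each $y\ne0$ there are $O(1)$ integers $y'\ne0$ such that $h_{12}=h[y,y']=0$ for some $h\in\mathcal H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Every $h\in\mathcal H$ has $\|h\|_\rho\ge1$. Consider the matrices with $\|h\|_\rho\le Z$, where $1\le Z\ll X$. Those with $h_{12}h_{21}\ne0$ number $O(x^{o(1)}Z^2)$, since their diagonal determines $h_{12}h_{21}$. The others have $h_{11}h_{22}=e$ and number $O(\rho Z)$. Now sum over dyadic $Z$.

(2) The matrix $h'=\mat1{-y}01h\mat1{y'}01$ satisfies $\|h'\|_\rho\asymp\|h\|_\rho$ and $h'_{12}=h[y,y']=0$. It has $O(1)$ possible diagonals, and $\|h'\|_\rho\gg1+|h'_{21}|$. Summing over $h_{21}'\ll X$ gives the claim.

(3) We have $h_{11}h_{22}=e$ and $h_{11}y'-h_{22}y=h_{21}yy'$. Hence $h_{11}y'/y$ and $h_{22}y/y'$ are integers with product $e$. This leaves $O(1)$ values for $y'/y$.
\end{proof}

\subsection{The first kernel}
If $h\in\sigma_k^{-1}\Gamma_0(\fq)\sigma_{k'}$, then $\mathbf y_kh$ is a multiple of $\mathbf y_{k'}$ modulo $\fq$. Therefore
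$$
q_0q_1\mid h_{12},\qquad su_0u_1\mid h[k,k'].
$$
Given $(h,k,k')$, the number of pairs $(q_0,q_1)$ is $x^{o(1)}$ if $h_{12}\ne0$, and is at most $Q^2$ in any case. The number of triples $(s,u_0,u_1)$ is $x^{o(1)}$ if $h[k,k']\ne0$, and is $O(SU^2)=O(QU)$ in any case.

We apply Lemma~\ref{lem:mat} with $e=1$, $\rho=K$ and $X\asymp X_1$. Up to factors $x^{o(1)}$, the contributions to $\sum_\bq\cK_1(\bq)$ are as follows.
\begin{itemize}
\item If neither $h_{12}$ nor $h[k,k']$ vanishes, part (1) gives $K^2(X_1+K)$.
\item If exactly one vanishes, part (2) gives $K^2Q^2$.
\item If both vanish, parts (2) and (3) give $KQ^3U$.
\end{itemize}
Since $K=N/R$, the definition of $X_1$ yields
\begin{equation}\label{eq:K1}
\sum_{\bq\in\mathcal Q}\cK_1(\bq)\ll x^{o(1)}K^2X_1.
\end{equation}

\subsection{The second kernel}
If $h\in\tau_t^{-1}\Gamma_0(\fq)\tau_{t'}$, then $h\mathbf v_{t'}$ is a multiple of $\mathbf v_t$ modulo $\fq$. Put $\tilde h:=aJ^{-1}hJ$. This is an integer matrix of determinant $a^2$, it determines $h$, and $\|\tilde h\|_{M/R}\asymp\|h\|_{M/R}$. Since $J\binom y1=\binom{b+y}a$, we obtain
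$$
sq_0u_0\mid\tilde h_{12},\qquad q_1u_1\mid\tilde h[ts,t's].
$$
We apply Lemma~\ref{lem:mat} with $e=a^2$, $\rho=M/R$ and $X\asymp X_2$, noting that $ts,t's\ll M/R$. Up to factors $x^{o(1)}$, the contributions to $\sum_\bq\cK_2(\bq)$ are as follows.
\begin{itemize}
\item If neither $\tilde h_{12}$ nor $\tilde h[ts,t's]$ vanishes, then $(\tilde h,t,t')$ leaves $x^{o(1)}$ choices for $(s,q_0,u_0)$, and then $x^{o(1)}$ choices for $(q_1,u_1)$. Part (1) gives $T^2(X_2+M/R)$.
\item If exactly one vanishes, we fix $(s,t,t')$ first. Part (2) gives $S_1T^2QU\le T^2Q^2$.
\item If both vanish, we fix $(s,t)$ first. Parts (2) and (3) give $S_1T(QU)^2\le T^2Q^4R/M$.
\end{itemize}
Hence
\begin{equation}\label{eq:K2}
\sum_{\bq\in\mathcal Q}\cK_2(\bq)\ll x^{o(1)}T^2X_2.
\end{equation}
By \eqref{eq:X1X2}, \eqref{eq:K1} and \eqref{eq:K2}, the expression \eqref{eq:afterGM} is
$$
\ll x^{1+o(1)}KTX_0^{-1/4}\ll x^{1-\delta/5}KT.
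$$
This proves Proposition~\ref{prop:count}.

\section{Proof of Theorem \ref{thm:II} and Corollary \ref{cor:II}}\label{sec:II}
\begin{proof}[Proof of Theorem~\ref{thm:II}]
Let $f=\alpha*\beta$ and $\delta=\varepsilon/2$, and assume that $\lambda\ne0$. All moduli are at most $RSU\le x^{2/3}$. Since $\lambda$ is divisor-bounded, Lemma~\ref{lem:trivial} and \eqref{eq:LS1} reduce the problem to bounding
$$
\sum_{\substack{(q,a)=1\\\Omega(q)\le Y}}\lambda(q)\Delta^\flat(f;q).
$$
We now open the convolution. Write its terms as $\lambda_1(r_0)\lambda_2(d_1s)\lambda_3(d_2u)$, with $d_1,d_2$ being $z_0$-smooth and $s,u$ rough. Put
$$
d=d_1d_2,\qquad r=r_0d,\qquad\text{so that}\quad q=rsu.
$$
Since $\Omega(q)\le Y$, we have $d\le y_0$ and $r\le Ry_0\le x^{1/2-\delta}$. By Lemma~\ref{lem:mahler}, every term has a coefficient $\lap1$. Each $q$ arises from at most $3^Y\lap1$ terms, and each $r$ from at most $3^Y$ triples $(r_0,d_1,d_2)$.

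The terms with $r\le x^{1/5}$ have $q\le x^{2/5}$, so they contribute $\lap x/F$ by \eqref{eq:LS2}. For the other terms we compare the moduli $rsu$ and $r$.

Since $su$ is rough, the characters of conductor at most $F$ to these two moduli are induced by the same primitive characters. There are at most $F^2$ of them. Moreover,
$$
\frac1{\varphi(rsu)}-\frac1{su\varphi(r)}\lap\frac1{rsuz_0},\qquad\sum_{(n,su)>1}|f(n)|\lap\frac x{z_0^{1/2}},
$$
the second bound by Cauchy's inequality. It follows that
\begin{equation}\label{eq:compare}
\Delta^\flat(f;rsu)=\sum_{n\equiv a\ (\mathrm{mod}\ r)}f(n)\left(\mathbf 1_{su\mid(n-a)/r}-\frac1{su}\right)+\frac{\Delta^\flat(f;r)}{su}+\mathcal E,\qquad\mathcal E\lap\frac{F^2x}{rsuz_0^{1/2}}.
\end{equation}
The terms $\mathcal E$ contribute $\lap xz_0^{-3/10}$ in total. The middle terms contribute $\lap x/F$ by \eqref{eq:LS2}.

To treat the first term of \eqref{eq:compare}, fix $d_1$, $d_2$, the value $j=\Omega(r)$, and a range $r\sim R_1$ with $x^{1/5}\le R_1\le Ry_0$. The coefficient then factors as $\gamma(r)c'(s,u)$, where
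$$
\gamma(r)=\lambda_1(r/d)\mathbf 1_{\Omega(r)=j},\qquad c'(s,u)=\lambda_2(d_1s)\lambda_3(d_2u)\mathbf 1_{\Omega(su)\le Y-j}.
$$
Lemma~\ref{lem:mahler} gives $\sup|\gamma|\cdot\sup|c'|\lap1$, so after rescaling we may assume that $\gamma\lap1$ and $c'\lap1$. Define $c$ by subtracting $\sum_{s,u}c'(s,u)/(su)$ from the value of $c'$ at $(1,1)$. Then $c$ satisfies the hypotheses of Proposition~\ref{prop:disp}, and the sum under consideration is
$$
\sum_{\substack{r\sim R_1,\ d\mid r\\(r,a)=1}}\gamma(r)\sum_{m\sim M}\beta_m\sum_{\substack{n\sim N\\mn\equiv a\ (\mathrm{mod}\ r)}}\alpha_nG\left(\frac{mn-a}r\right).
$$
We have $\alpha_n\lap1$, since $\alpha$ is divisor-bounded and supported on rough numbers. Also \eqref{eq:cond} implies \eqref{eq:hyp} with $R_1$ in place of $R$. By Cauchy's inequality and Proposition~\ref{prop:disp}, the sum is
$$
\lap\left(\frac{R_1M}d\right)^{1/2}\left(\frac{MN^2}{dR_1z_0^{1/2}}\right)^{1/2}=\frac x{d_1d_2z_0^{1/4}}.
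$$
Summation over $d_1,d_2,j$ and $R_1$ costs only a power of $\log x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:II}]
Let $\theta=\theta(\nu)$ and $D=x^{\theta-\varepsilon}$, and assume that $\lambda\neq0$.

Suppose first that $\theta=(8-\nu)/13$. Since $\nu\ge5/12$, we have $1-\nu\le\theta\le7/12$. We may therefore apply Lemma~\ref{lem:refine} with $D_1=Nx^{-\varepsilon}$ and $D_2=Mx^{-\varepsilon}$. This gives the first two conditions in \eqref{eq:cond}, together with $S\le x^{\theta-\nu}$ and $U\le x^{\theta+\nu-1}$. Consequently
$$
SU\le x^{2\theta-1}\le x^{1/6},\qquad R^2S^7U^8\le D^2S^5U^6\le x^{13\theta+\nu-6-2\varepsilon}=x^{2-2\varepsilon}.
$$

Suppose next that $\theta=(1+3\nu)/4$. We use a single factorization of $\lambda$, with $R=Nx^{-\varepsilon}$, $S=1$ and $U=x^{(1-\nu)/4}\le x^{1/6}$. Then $R^2U^8=x^{2-2\varepsilon}$. In both cases Theorem~\ref{thm:II} applies.
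\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We may take $D=x^{25/43-\varepsilon}$. Write $\mathcal L(f):=\sum_{(q,a)=1}\lambda(q)\Delta(f;q)$, and let $\varrho$ be the indicator function of the rough numbers. The sum in the theorem is $\mathcal L(f)+O((\log x)^{O(1)})$, where $f$ is the indicator function of the primes up to $x$.

Put $x_0=x/(\log x)^C$ with $C$ large. Lemma~\ref{lem:trivial} lets us discard the primes up to $x_0$ and insert the prime powers. By partial summation it is enough to prove
\begin{equation}\label{eq:final}
\mathcal L\left(\varrho\Lambda\mathbf 1_{(x_0,y]}\right)\ll_A\frac x{(\log x)^A}\qquad(x_0\le y\le x).
\end{equation}

Let $V=x^{1/3}$. On the integers exceeding $V$, Vaughan's identity \cite[Chapter 13]{IK} reads
$$
\Lambda=\mu_{\le V}*\log-(\mu_{\le V}*\Lambda_{\le V})*1+(\mu_{>V}*1)*\Lambda_{>V}.
$$
As $\varrho$ is completely multiplicative, we may multiply every factor by it. We also split $\mu_{\le V}*\Lambda_{\le V}$ according to whether its argument exceeds $V$. This leaves two kinds of terms.

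\subsection{Type-I terms}
These are $(\varrho\kappa)*(\varrho\log^i)$ with $i\in\{0,1\}$, where $\kappa$ is supported on $[1,V]$ and $|\kappa|\le\log x$. In the second factor write $\varrho(v)=\sum_{d\mid v}\mu(d)$, the sum being over $z_0$-smooth $d$.

Restricting this sum to $\Omega(d)\le Y$ changes the convolution only at integers $n$ with $\Omega(n)>Y$. By \eqref{eq:rankin} and Lemma~\ref{lem:trivial}, the change is negligible. We then have $d\le y_0$. For fixed $l\le V$, $d$ and $q$,
$$
\sum_{x_0<ldv\le y}(\log dv)^i\left(\mathbf 1_{ldv\equiv a\ (\mathrm{mod}\ q)}-\frac{\mathbf 1_{(ldv,q)=1}}{\varphi(q)}\right)\ll\tau(q)\log x.
$$
The total contribution is $\ll x^{o(1)}Vy_0D\ll x^{11/12}$.

\subsection{Type-II terms}
These are
$$
\big(\varrho\,(\mu_{\le V}*\Lambda_{\le V})\mathbf 1_{>V}\big)*\varrho\qquad\text{and}\qquad\big(\varrho\,(\mu_{>V}*1)\big)*(\varrho\Lambda_{>V}).
$$
When the product of the two variables lies in $(x_0,y]$, each of them exceeds $x^{1/3}/(\log x)^C$.

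Split the variables into intervals $(N,(1+\zeta)N]$ and $(M,(1+\zeta)M]$, where $\zeta=(\log x)^{-C'}$ and $C'$ is large. The boxes that meet the boundary of the region $x_0<mn\le y$ together give a function supported on $O(\zeta x)$ integers. They are negligible by Lemma~\ref{lem:trivial}. There remain $(\log x)^{O(1)}$ complete boxes, each with $x_0\le MN\le x$. In each of them we name the variables so that $N\le M$.

After division by $\log x$, the two sequences in a box form a standard pair. To check \eqref{eq:SW}, discard the negligible set of $n$ divisible by the square of a prime $p\ge z_0$, and write $n=pn'$ with $p$ the largest prime factor of $n$. For fixed $n'$, the coefficient is a sum of $\tau(n')^{O(1)}$ functions of $p$. Each is supported on an interval, where it is constant or a constant multiple of $\log p$. Since $p\ge z_0$, the Siegel--Walfisz theorem saves any power of $\log x$ in the sum over $p$.

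Put $X=MN$ and $N=X^\nu$. Then $0.33\le\nu\le1/2$, and $\lambda$ is well-factorable of level $X^\theta$ with $\theta=25/43-\varepsilon/2$. If $\nu\ge5/12$, we apply Corollary~\ref{cor:II} with $X$ in place of $x$, since $\theta(\nu)\ge25/43$.

If $0.33\le\nu<5/12$, we apply Lemma~\ref{lem:BFI} with $D_1=NX^{-\delta}$ and $D_2=X^\theta/D_1$, for a small $\delta>0$. Its hypotheses follow from
$$
\theta+\nu<\frac{25}{43}+\frac5{12}<1,\qquad5\theta-3\nu<\frac{125}{43}-0.99<2,\qquad4\theta-\nu<\frac{100}{43}-0.33<2.
$$
Thus every box contributes $O_A(x/(\log x)^A)$ for every $A$. This proves \eqref{eq:final}, and Theorem~\ref{thm:main} follows. \qed

\begin{thebibliography}{99}
\bibitem{BFI} E. Bombieri, J. B. Friedlander and H. Iwaniec, \emph{Primes in arithmetic progressions to large moduli}, Acta Math. 156 (1986), 203--251.
\bibitem{Dr} S. Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method}, Proc. London Math. Soc. 114 (2017), 684--732.
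\bibitem{Fo} \'E. Fouvry, \emph{Autour du th\'eor\`eme de Bombieri--Vinogradov}, Acta Math. 152 (1984), 219--244.
\bibitem{FI} \'E. Fouvry and H. Iwaniec, \emph{Primes in arithmetic progressions}, Acta Arith. 42 (1983), 197--218.
\bibitem{GM} L. Grimmelt and J. Merikoski, \emph{Weighted averages of $\SL_2(\mathbb R)$ automorphic kernel, Part I: non-oscillatory functions}, arXiv:2505.00489.
\bibitem{GM2} L. Grimmelt and J. Merikoski, \emph{On the greatest prime factor and uniform equidistribution of quadratic polynomials}, arXiv:2505.00493.
\bibitem{Iw} H. Iwaniec, \emph{A new form of the error term in the linear sieve}, Acta Arith. 37 (1980), 307--320.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Li} R. Li, \emph{Primes in arithmetic progressions to large moduli with multilinear weights}, arXiv preprint, November 2026.
\bibitem{Lic} J. D. Lichtman, \emph{Primes in arithmetic progressions to large moduli, and Goldbach beyond the square-root barrier}, arXiv:2309.08522.
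\bibitem{Ma} K. Mahler, \emph{On some inequalities for polynomials in several variables}, J. London Math. Soc. 37 (1962), 341--344.
\bibitem{M1} J. Maynard, \emph{Primes in arithmetic progressions to large moduli I: fixed residue classes}, Mem. Amer. Math. Soc. 306 (2025).
\bibitem{M2} J. Maynard, \emph{Primes in arithmetic progressions to large moduli II: well-factorable estimates}, Mem. Amer. Math. Soc. 306 (2025).
\bibitem{Pa} A. Pascadi, \emph{On the exponents of distribution of primes and smooth numbers}, arXiv:2505.00653.
\bibitem{Se} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965), 1--15.
\bibitem{Ya} Z. Yang, \emph{Convolution-type Bombieri--Vinogradov theorem with well-factorable weights, and its applications}, arXiv:2608.13299.
\end{thebibliography}

\end{document}
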